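\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,dsfont,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\one}{\mathds{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Covering number on self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a planar self-affine set with the strong open set condition whose linear parts are strongly irreducible and not conjugate to similarities. If the affinity dimension $s$ is not an integer, we prove that the $r$-covering number of $K$ is asymptotic to $cr^{-s}$ with $0<c<\infty$, and that $K$ is Minkowski measurable. For Zariski dense systems in $\R^d$ with non-integer $s<d$, the corresponding limits exist without any separation condition, and they are positive for almost all translations if the norms are less than $1/2$. In contrast to self-similar sets, there is no lattice case.
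\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$ and let $\Phi=(f_1,\ldots,f_\kappa)$ consist of affine maps $f_i(x)=A_ix+v_i$, where $A_i\in GL_d(\R)$, $\|A_i\|<1$, and $v_i\in\R^d$. The \emph{self-affine set} of $\Phi$ is the only non-empty compact solution of $K=\bigcup_if_i(K)$; see \cite{Hut}. For a bounded $E\subset\R^d$, write $N_r(E)$ for the smallest cardinality of a cover of $E$ by closed balls of radius $r$, and $[E]_r$ for the closed $r$-neighbourhood of $E$. The set $E$ is \emph{Minkowski measurable} in dimension $s$ if $r^{s-d}\LL^d([E]_r)$ has a positive and finite limit as $r\downarrow0$.

When the maps are similarities, the asymptotics of these quantities are known. Lalley \cite{Lal} proved, under a separation condition, that $r^sN_r(K)$ converges to a positive constant unless the logarithms of the contraction ratios lie in a lattice, in which case it is asymptotically periodic in $\log r$. Gatzouras \cite{Gat} proved the counterpart for $\LL^d([K]_r)$. Lalley's theorem was carried over to graph-directed sets by Hambly and Nyberg \cite{HN}, and to inhomogeneous graph-directed sets with the strong open set condition by B\'ar\'any, K\"aenm\"aki, and Nissinen \cite{BKN}. For results showing that the oscillation in the lattice case really occurs, see \cite{KPW,KW,FL}. All of these works use that a similarity maps balls to balls, which gives a renewal equation in the single variable $r$. Our aim is to prove Lalley's theorem for self-affine sets, where no such equation is available.

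Let $\alpha_1(g)\ge\cdots\ge\alpha_d(g)$ be the singular values of $g\in GL_d(\R)$. For $0<s<d$ and $k=\lfloor s\rfloor$, put $\varphi^s(g)=\alpha_1(g)\cdots\alpha_k(g)\alpha_{k+1}(g)^{s-k}$. The system has \emph{affinity dimension} $s$ if
\[
 \lim_{n\to\infty}\frac1n\log\sum_{i_1,\ldots,i_n}\varphi^s(A_{i_1}\cdots A_{i_n})=0.
\]
Falconer \cite{Fal} and Solomyak \cite{Sol} proved that, if all the norms are less than $1/2$, then the Hausdorff and Minkowski dimensions of $K$ equal $s$ for almost all translations. B\'ar\'any, Hochman, and Rapaport \cite{BHR} proved the same for every Zariski dense planar system with the strong open set condition; see \cite{HR} for systems with overlaps. Here $\Phi$ is \emph{Zariski dense} if no non-zero homogeneous polynomial in the matrix entries vanishes on all products $A_{i_1}\cdots A_{i_n}$. For $d=2$, this says that the matrices preserve no finite union of lines and are not simultaneously conjugate to similarities. The \emph{strong open set condition (SOSC)} asks for an open set $U$ that meets $K$ and whose images $f_i(U)$ are pairwise disjoint subsets of $U$.

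For the covering number, these theorems give $N_r(K)=r^{-s+o(1)}$. Our first result replaces this by an exact asymptotic formula, under the hypotheses of \cite{BHR} and for every non-integer dimension.

\begin{theorem}\label{thm:plane}
Let $\Phi$ be a Zariski dense system on $\R^2$ with the SOSC and affinity dimension $s\in(0,2)\setminus\{1\}$. Then there is a constant $0<c<\infty$ such that
\[
 \lim_{r\downarrow0}r^sN_r(K)=c.
\]
Moreover, $K$ is Minkowski measurable in dimension $s$.
\end{theorem}

The second result holds in every dimension and allows arbitrary overlaps.

\begin{theorem}\label{thm:general}
Let $\Phi$ be a Zariski dense system on $\R^d$ with affinity dimension $s\in(0,d)\setminus\Z$.
\begin{enumerate}
\item The limits $\lim_{r\downarrow0}r^sN_r(K)$ and $\lim_{r\downarrow0}r^{s-d}\LL^d([K]_r)$ exist and are finite.
\item If $\|A_i\|<1/2$ for all $i$, then both limits are positive for Lebesgue almost every $(v_1,\ldots,v_\kappa)\in\R^{d\kappa}$.
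\end{enumerate}
\end{theorem}

Thus the periodic alternative of \cite{Lal,BKN} never arises for these systems. Lattice self-similar sets show that Zariski density cannot simply be omitted, and the choice $v_1=\cdots=v_\kappa=0$ shows that the limits in Theorem \ref{thm:general} can vanish. We make no claim for integer $s$. For self-similar sets, positivity of the limit comes from Ahlfors regularity, but the sets in Theorem \ref{thm:plane} need not be Ahlfors regular \cite{BKY}. To our knowledge, even the bound $N_r(K)\ge cr^{-s}$ is new in this generality. For $s>1$ we obtain it by proving that the natural measures on $K$ have absolutely continuous projections in almost every Furstenberg direction.

To prove convergence, we replace balls by infinitely eccentric ellipsoids, a family that affine maps do preserve. This gives a renewal inequality on a flag manifold, which we treat by the methods of Kesten \cite{Kes} and Guivarc'h and Le Page \cite{GL}. We then show that the limit can be transferred back to balls. To prove positivity in the plane, we use that a small change of direction translates the projections of distant cylinders relative to each other. Extracting a convolution from the variation of the direction is an idea of \cite{BHR}, and combining almost full dimension with Fourier decay to get absolute continuity is an idea of Shmerkin \cite{Shm}. We do not use the results of either paper.

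In \S\ref{sec:pre}, we construct the measures we need and prove the renewal theorem. Theorem \ref{thm:general} is proved in \S\ref{sec:general} and Theorem \ref{thm:plane} in \S\ref{sec:plane}.

\section{Preliminaries}\label{sec:pre}

Throughout, $\Phi$ is as in Theorem \ref{thm:general} and $k=\lfloor s\rfloor$. The letters $c$ and $C$ denote positive constants whose values may change, and $\asymp$ means equality up to such factors. We put $\lambda=\max_i\|A_i\|$ and $\lambda_0=\min_i\alpha_d(A_i)$, and we agree that $\alpha_0=\infty$ and $\alpha_{d+1}=0$.

\subsection{Words and flags}
Let $\Sigma=\{1,\ldots,\kappa\}^{\mathbb N}$ and let $\Pi\colon\Sigma\to K$ be the coding map. For a word $w=w_1\cdots w_n$, write $A_w=A_{w_1}\cdots A_{w_n}$, $f_w=f_{w_1}\circ\cdots\circ f_{w_n}$, $K_w=f_w(K)$, and $w^-=w_1\cdots w_{n-1}$. The cylinder of $w$ is $[w]\subset\Sigma$.

Let $\FF$ be the compact space of flags $\eta=(V,W)$, where $V\subset W$ are subspaces of dimensions $k$ and $k+1$. The index $j$ will range over $\{k,k+1\}$. Let $\eta^j\in\wedge^j\R^d$ be a unit vector representing the $j$-dimensional member of $\eta$, and abbreviate $(\wedge^jg)\eta^j$ to $g\eta^j$. With $s_k=k+1-s$, $s_{k+1}=s-k$, and $s_*=\min_js_j>0$, define
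\[
 \varphi(g,\eta)=\prod_j|g\eta^j|^{s_j},\qquad
 \sigma(g,\eta)=\log\frac{|g\eta^{k+1}|}{|g\eta^k|}.
\]
These are a multiplicative and an additive cocycle. We have $\varphi^s(g)=\prod_j\|\wedge^jg\|^{s_j}$ and $\alpha_d(g)\le e^{\sigma(g,\eta)}\le\|g\|$. We use the same notation when $g$ is replaced by a pair $L=(L_k,L_{k+1})$ of operators on the two exterior powers, and we write $L(g)=(\wedge^jg/\|\wedge^jg\|)_j$.

Zariski density enters mainly through two facts, which also hold for the transposed matrices.
\begin{enumerate}
\item[(Z1)] Given $\eta\in\FF$ and finitely many non-zero linear maps on the spaces $\wedge^j\R^d$, there is a word $w$ such that none of these maps annihilates the corresponding vector $A_w\eta^j$.
\item[(Z2)] Some $A_w$ has $d$ distinct positive eigenvalues.
\end{enumerate}
The first holds because a product of non-zero homogeneous polynomials is non-zero. The second follows, after squaring, from the theorem that a Zariski dense subsemigroup of $GL_d(\R)$ contains a matrix whose eigenvalues have distinct moduli; see \cite{GM} and \cite[Chapter 6]{BQ}.

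\subsection{Equilibrium measures}
The following construction is modelled on \cite{GL}, and it produces versions of K\"aenm\"aki's equilibrium measure \cite{Kae}. By the Schauder--Tychonoff theorem, there are probability measures $\nu_+,\nu$ on $\FF$ and numbers $\vartheta_+,\vartheta>0$ such that
\begin{equation}\label{eq:eigen}
\begin{split}
 \sum_i\int\varphi(A_i,\xi)f(A_i\xi)\dd\nu_+(\xi)&=\vartheta_+\int f\dd\nu_+,\\
 \sum_i\int\varphi(A_i^\top,\eta)f(A_i^\top\eta)\dd\nu(\eta)&=\vartheta\int f\dd\nu
\end{split}
\end{equation}
for all bounded Borel $f$. Their supports are invariant under the $A_i$ and the $A_i^\top$, respectively. By (Z1) and compactness, the integral of $\varphi(L,\cdot)\varphi(L',\cdot)$ against either measure is bounded below, uniformly over pairs $L,L'$ of operators of norm one. This has two consequences. First,
\[
 h(g):=\int\varphi(g,\xi)\dd\nu_+(\xi)\asymp\varphi^s(g).
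\]
Hence $\sum_{|w|=n}\varphi^s(A_w)\asymp\vartheta_+^n$ and $\vartheta_+=1$. Likewise $\vartheta=1$. Second, say that $\eta$ is \emph{adapted} to $g$ if $|g^\top\eta^j|\ge c_0\|\wedge^jg\|$ for both $j$. We may fix $c_0>0$ so that
\begin{equation}\label{eq:adapted}
 \nu\{\eta:\eta\text{ is adapted to both }g\text{ and }g'\}\ge c_0\qquad\text{for all }g,g'\in GL_d(\R).
\end{equation}

Since $\sum_ih(gA_i)=h(g)$, the formula $\mu[w]=h(A_w)$ defines a probability measure on $\Sigma$. As $\alpha_{k+1}(A_{wi})\le\lambda\alpha_{k+1}(A_w)$, every interval $I$ of length one satisfies
\begin{equation}\label{eq:window1}
 \sum_{w\,:\,\log\alpha_{k+1}(A_w)\in I}\varphi^s(A_w)\le C.
\end{equation}

The function $q(\eta)=\int\prod_j|\langle\eta^j,\xi^j\rangle|^{s_j}\dd\nu_+(\xi)$ is continuous, and it is positive by (Z1). By \eqref{eq:eigen},
\[
 \mu_\eta[w]=\varphi(A_w^\top,\eta)\frac{q(A_w^\top\eta)}{q(\eta)}
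 =\frac1{q(\eta)}\int\prod_j|\langle\eta^j,A_w\xi^j\rangle|^{s_j}\dd\nu_+(\xi)
\]
defines a probability measure on $\Sigma$ for each $\eta$. The first expression gives $\mu_\eta[ww']=\mu_\eta[w]\mu_{A_w^\top\eta}[w']$, and the second gives the total variation bound
\begin{equation}\label{eq:holder}
 \|\mu_\eta-\mu_{\eta'}\|\le C\dist(\eta,\eta')^{s_*}.
\end{equation}
Let $\nu_0$ be the probability measure proportional to $q\nu$, and let $\PP=\int\delta_\eta\times\mu_\eta\dd\nu_0(\eta)$. By \eqref{eq:eigen}, $\PP$ is invariant under
\[
 T(\eta,\omega)=(A_{\omega_1}^\top\eta,\omega_2\omega_3\cdots).
\]
Let $S_n$ be the Birkhoff sums of a Borel function on $\FF\times\Sigma$ that is at most $\log\lambda$. Then, for every $f\ge0$ and every interval $I$ of length one,
\begin{equation}\label{eq:window2}
 \sum_{n\ge0}\int_{\{S_n\in I\}}f\circ T^n\dd\PP\le C\int f\dd\PP.
\end{equation}
Indeed, in the natural extension the left-hand side equals $\int f\cdot\#\{n:S_n\circ T^{-n}\in I\}\dd\PP$.

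We use the following observation, familiar from \cite{GR}, twice. Let $X(\omega|_n)$ be a bounded martingale for $\mu$ or $\mu_\eta$. Then, almost surely,
\begin{equation}\label{eq:mart}
 X(\omega|_nw)-X(\omega|_n)\to0\qquad\text{for every word }w.
\end{equation}
This holds because the increments over $|w|$ steps are square summable in $L^2$, and the conditional probability of the continuation $w$ is bounded below.

\begin{lemma}\label{lem:gap}
For $\mu$-almost every $\omega$ and both $j$, we have $\alpha_{j+1}(A_{\omega|_n})/\alpha_j(A_{\omega|_n})\to0$.
\end{lemma}

\begin{proof}
For a pair $L$ of non-zero operators, let $m_L$ be the normalized image of $\varphi(L,\cdot)\nu_+$ under $\xi\mapsto(\R L_j\xi^j)_j$. It depends continuously on $L$, since the weight vanishes where the map is undefined. By \eqref{eq:eigen}, $m_{A_{\omega|_n}}$ is a measure-valued martingale. By \eqref{eq:mart}, almost surely every limit point $L$ of $L(A_{\omega|_n})$ satisfies $m_{LA_w}=m_L$ for all $w$.

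Let $A_z$ be as in (Z2). Then $L(A_z^n)$ converges to a pair $L'$ of rank one operators. By (Z1), both components of $LA_yL'$ are non-zero for some word $y$. Taking $w=yz^n$ shows that $m_L=m_{LA_yL'}$ is a Dirac mass. By (Z1) again, this is impossible if some $L_j$ has rank at least two. So all limit points have rank one, which is the claim.
\end{proof}

\subsection{Renewal theorem on flags}
Matrices act on $\FF\times\R$ by $g\cdot(\eta,u)=(g\eta,u+\sigma(g,\eta))$. Define
\[
 Pf(\eta,u)=\sum_i\mu_\eta[i]f(A_i^\top\cdot(\eta,u)),\qquad Gf=\sum_{n\ge0}P^nf,
\]
and $\chi=-\int\sigma(A_{\omega_1}^\top,\eta)\dd\PP>0$. Integrals over $\FF\times\R$ are taken with respect to $\nu_0\times\LL^1$. By \eqref{eq:window2} and Fubini's theorem,
\begin{equation}\label{eq:green}
 \int_{\FF\times[t,t+1]}G|f|\le C\|f\|_1\qquad\text{for all }t\in\R.
\end{equation}
If $f$ is bounded and vanishes for $u$ near $-\infty$, then the invariance of $\PP$ gives
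\begin{equation}\label{eq:flux}
 \int_{\FF\times(-\infty,t]}(f-Pf)=\iint_{t+\sigma(A_{\omega_1}^\top,\eta)}^tf(A_{\omega_1}^\top\eta,u)\dd u\dd\PP(\eta,\omega).
\end{equation}

The next result is a variant of the renewal theorems in \cite{Kes,GL}. We include a proof because our potential involves two representations. The argument excluding a lattice is in the spirit of Benoist \cite{Ben}.

\begin{theorem}\label{thm:renewal}
If $f\in L^1(\FF\times\R)$, then $\int_{\FF\times[t,t+1]}|Gf-\chi^{-1}\int f|\to0$ as $t\to\infty$.
\end{theorem}

\begin{proof}
By \eqref{eq:green}, we may assume that $f$ is continuous and compactly supported. Then
\[
 q(\eta)Gf(\eta,u)=\sum_w\varphi^s(A_w)\tilde f\bigl(L(A_w^\top),\eta,u+\log\alpha_{k+1}(A_w)\bigr),
\]
where $\tilde f(L,\eta,u)=\varphi(L,\eta)(qf)(L\cdot(\eta,u))$. The function $\tilde f$ extends continuously to all $L$ in the closure of $L(GL_d(\R))$. Since $\varphi(L,\eta)\le e^{-s_*|\sigma(L,\eta)|}$, it satisfies $|\tilde f|\le Ce^{-s_*|u|}$. By \eqref{eq:window1}, $Gf$ is therefore bounded and uniformly continuous. Every locally uniform limit $H$ of $Gf(\cdot,t_n+\cdot)$ with $t_n\to\infty$ is bounded, uniformly continuous, and satisfies $PH=H$. It suffices to show that such an $H$ is constant, since \eqref{eq:flux} applied to $Gf$ then identifies the constant.

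Let $\Gamma$ be the semigroup generated by the $A_i^\top$. Take $B\in\Gamma$ as in (Z2), and let $\xi$ be its attracting flag. By (Z1), $\xi$ lies in the closure of every $\Gamma$-orbit. Let $p_j(g)$ be the leading principal $j\times j$ minor of $g$ in an eigenbasis of $B$, ordered by decreasing eigenvalues, with $p_0=1$. Put $\Gamma'=\{g\in\Gamma:p_k(g)p_{k+1}(g)\ne0\}$.

We claim that $b(g)=\log|p_{k+1}(g)/p_k(g)|$ is a period of $H$ in the variable $u$ for every $g\in\Gamma'$. Put $H'=H(\cdot,\cdot+b(g))$, fix $(\eta,u)$, and let $X_n=A_{\omega|_n}^\top\cdot(\eta,u)$. Both $H(X_n)$ and $H'(X_n)$ are bounded martingales for $\mu_\eta$. Fix a typical $\omega$ and a subsequence along which the flag of $X_n$ converges, say to $\bar\eta$. The distance between $B^mg\cdot(\xi,0)$ and $B^m\cdot(\xi,b(g))$ tends to zero as $m\to\infty$. Given $\eps>0$, we can thus choose first $m$, and then $y\in\Gamma$ with $y\bar\eta$ close to $\xi$, so that
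\[
 |H(B^mgy\cdot X_n)-H'(B^my\cdot X_n)|\le\eps
\]
eventually along the subsequence. By \eqref{eq:mart}, the two martingales have the same limit. Hence $H(\eta,u)=H'(\eta,u)$, as claimed.

Suppose that the closed group of periods is discrete. For $x,y\in\Gamma'$, the Cauchy--Binet formula shows that
\[
 E_j(m)=\frac{p_j(xB^my)}{p_j(x)p_j(B)^mp_j(y)}
\]
is a linear combination of $m$th powers of positive numbers and tends to $1$. For large $m$, the number $\log(E_{k+1}(m)/E_k(m))$ is a period, and hence zero. So $E_k(m)=E_{k+1}(m)$ for all large $m$, and therefore also for $m=0$. That is,
\[
 p_k(xy)p_{k+1}(x)p_{k+1}(y)=p_{k+1}(xy)p_k(x)p_k(y).
\]
By Zariski density, this holds for all matrices $x,y$. It fails when $x=y^{-1}$ is the rotation by $\pi/4$ in the coordinates $k,k+1$, or in the coordinates $1,2$ if $k=0$.

Thus $H$ does not depend on $u$. The sets where it is maximal and minimal are closed and $\Gamma$-invariant, so both contain $\xi$. Hence $H$ is constant.
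\end{proof}

\section{Zariski dense self-affine sets}\label{sec:general}

In \S\ref{sec:slices}, we apply Theorem \ref{thm:renewal} to a degenerate form of the covering number. In \S\ref{sec:limit}, we compare it with the covering number itself. Typical translations are treated in \S\ref{sec:typical}.

\subsection{Covering number of slices}\label{sec:slices}
Let $F(E)$ be either $N_1(E)$ or $\LL^d([E]_1)$. We must show that $r^sF(K/r)$ converges. The set function $F$ is isometry invariant, monotone, subadditive, additive on sets at distance greater than $2$, and comparable to $N_1$. Moreover, $F(tE)$ is non-decreasing in $t>0$, and
\begin{equation}\label{eq:stable}
 E\subset[E']_\eps\quad\Longrightarrow\quad F(e^{-\eps}E)\le e^{d\eps}F(E').
\end{equation}
For the volume, the last two properties follow from Kneser's inequality \cite{Kne}, which states that $\LL^d([E]_{tr})\le t^d\LL^d([E]_r)$ for $t\ge1$.

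For a bounded $Y\subset\R$, let $\Theta(Y)=\lim_{R\to\infty}R^{-k}F([0,R]^k\times Y)$, where $\R^{k+1}$ is regarded as a subspace of $\R^d$. The limit exists by subadditivity. Tiling a large cube by cubes of side $R\ge1$ and removing neighbourhoods of their walls gives
\begin{equation}\label{eq:theta}
 |F([0,R]^k\times Y)-R^k\Theta(Y)|\le CR^{k-1}N_1(Y).
\end{equation}
For $\eta=(V,W)$, let $n_\eta$ be a unit vector in $W\cap V^\perp$. For compact $E$ and $y\in V$, put $E_{\eta,y}=\{\langle x,n_\eta\rangle:x\in E,\ \pr_Vx=y\}$, where $\pr$ denotes orthogonal projection. Define
\[
 \Psi(\eta,u;E)=e^{-(s-k)u}\int_V\Theta(e^uE_{\eta,y})\dd\LL^k(y),\qquad
 \psi(\eta,u)=\frac{\Psi(\eta,u;K)}{q(\eta)}.
\]
Define $\Psi_0$ and $\psi_0$ in the same way, with $\LL^1([Y]_1)$ in place of $\Theta(Y)$. Then $\Psi\asymp\Psi_0$, and
\[
 \Psi_0(\eta,u;E)=e^{(k+1-s)u}\LL^{k+1}(E^{\eta,u}),\qquad\text{where }E^{\eta,u}=\pr_WE+[-e^{-u},e^{-u}]n_\eta.
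\]

If $\eta'=g^\top\eta=(V',W')$, then $\pr_Vg$ factors through an isomorphism $V'\to V$ with Jacobian $|g^\top\eta^k|$. On each fibre, the coordinate $\langle x,n_{\eta'}\rangle$ is multiplied by $\pm e^{\sigma(g^\top,\eta)}$ and translated. Therefore
\begin{equation}\label{eq:cov}
 \Psi(\eta,u;gE+v)=\varphi(g^\top,\eta)\Psi(g^\top\cdot(\eta,u);E),
\end{equation}
and the same holds for $\Psi_0$.

\begin{lemma}\label{lem:slices}
On $\FF\times[0,\infty)$, the function $\psi$ is bounded, and $P\psi-\psi$ is non-negative and integrable. There is $c_F\in[0,\infty)$ such that
\[
 \lim_{t\to\infty}\int\sup_{t\le u\le t+1}|\psi(\eta,u)-c_F|\dd\nu(\eta)=0.
\]
The same holds for $\psi_0$, with a limit comparable to $c_F$.
\end{lemma}

\begin{proof}
Subadditivity and \eqref{eq:cov} give $\psi\le P\psi$. The function $\psi$ is bounded for $u\in[\log\lambda_0,0]$, so by induction it is bounded for $u\ge0$. Put $\tilde\psi=\psi\one_{\{u\ge0\}}$ and $f=\tilde\psi-P\tilde\psi$, so that $\tilde\psi=Gf$. The function $f$ is bounded, vanishes for $u<0$, and equals $\psi-P\psi\le0$ for $u\ge-\log\lambda_0$. By \eqref{eq:flux} applied to $\tilde\psi$, it is integrable. Theorem \ref{thm:renewal} gives convergence to $c_F=\chi^{-1}\int f$ in $L^1(\FF\times[t,t+1])$. Since $e^{su}\psi(\eta,u)$ is non-decreasing in $u$, the supremum in the statement is at most $C\eps+C\eps^{-1}\int_{t-1}^{t+2}|\psi-c_F|\dd u$ for every $\eps\in(0,1)$. This finishes the proof for $\psi$, and the proof for $\psi_0$ is the same.
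\end{proof}

\subsection{Existence of the limit}\label{sec:limit}
We show that $r^sF(K/r)\to c_F$. We cut $K$ into cylinders whose $(k+1)$th singular value is a large multiple of $r$. Lemma \ref{lem:single} evaluates $F$ on one such cylinder, and Lemma \ref{lem:overlap} shows that their overlaps are negligible.

First we record some linear algebra. Let $\eta$ be adapted to $g$, let $\eta'=g^\top\eta$, and let $E$ and $E'$ be the $j$-dimensional members of $\eta$ and $\eta'$. Then
\begin{equation}\label{eq:linear}
\begin{aligned}
 &|g\eta'^j|\ge|\langle\eta^j,g\eta'^j\rangle|=|g^\top\eta^j|\ge c_0\|\wedge^jg\|,\\
 &|\pr_Egx|\ge c_0|gx|\ge c_0^2\alpha_j(g)|x|&&\text{for }x\in E'\setminus\{0\},\\
 &gx\perp E\quad\text{and}\quad|gx|\le c_0^{-1}\alpha_{j+1}(g)|x|&&\text{for }x\perp E'.
\end{aligned}
\end{equation}
The second line follows from the first, which bounds from below the Jacobians of $\pr_E$ on $gE'$ and of $g$ on $E'$. The third follows from $\|\wedge^{j+1}g\||x|\ge|g\eta'^j\wedge gx|\ge|\langle\eta^j,g\eta'^j\rangle||gx|$.

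Fix a small $\eps>0$ and $\ell\ge1$. In this subsection, the constants $C$ depend only on $\Phi$. For $\eta=(V,W)$ and $\rho\in(0,1)$, put
\[
 Z_i=\pr_V\{x\in K:i\le\eps^{-1}e^\ell\langle x,n_\eta\rangle\le i+1\},\qquad
 \CC_\rho(\eta)=V\cap\bigcup_{i\in\Z}([Z_i]_\rho\setminus Z_i).
\]
The sets $Z_i$ are compact, and finitely many of them are non-empty. Hence $D_\rho(\eta)=\LL^k(\CC_\rho(\eta))$ is bounded and tends to zero pointwise as $\rho\downarrow0$. By construction,
\begin{equation}\label{eq:collar}
 y\notin\CC_\rho(\eta),\quad|y'-y|\le\rho\quad\Longrightarrow\quad K_{\eta,y'}\subset[K_{\eta,y}]_{\eps e^{-\ell}}.
\end{equation}

\begin{lemma}\label{lem:single}
There is $\gamma=\gamma(\eps,\ell)>0$ such that the following holds for every $\rho$ and all sufficiently large $\Lambda$. Suppose that
\begin{equation}\label{eq:shape}
 \alpha_k(g)\ge\Lambda,\qquad\lambda_0e^\ell\le\alpha_{k+1}(g)\le e^\ell,\qquad\alpha_{k+2}(g)\le\Lambda^{-1},
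\end{equation}
that $\eta$ is adapted to $g$, and that $\eta'=g^\top\eta$ satisfies $D_\rho(\eta')\le\gamma$. Then
\[
 \Bigl|\frac{F(gK)}{h(g)}-c_F\Bigr|\le C\eps+C\sup_{|u-\ell|\le C}|\psi(\eta',u)-c_F|.
\]
\end{lemma}

\begin{proof}
Write $\eta'=(V',W')$, $\CC=\CC_\rho(\eta')$, and $u=\sigma(g,\eta')$. By \eqref{eq:linear}, $|u-\ell|\le C$. Identify $gW'$ isometrically with $gV'\times\R$ so that $gn_{\eta'}=(b,e^u)$, where $|b|\le Ce^\ell$. For $x\in K$ with $y=\pr_{V'}x$ and $z=\langle x,n_{\eta'}\rangle$, the point $gx$ is within $C/\Lambda$ of $(gy+zb,e^uz)$. We claim that $F(gK)/|g\eta'^k|$ lies between the two numbers
\begin{equation}\label{eq:between}
 e^{\pm C\eps}\int_{V'}\Theta(e^{u\pm C\eps}K_{\eta',y})\dd y\pm\eps.
\end{equation}
For $k=0$ this is \eqref{eq:stable}, so let $k\ge1$.

Partition $gV'$ into cubes $Q$ of large side $R$, and let $X_Q$ consist of the points $gx$, $x\in K$, for which $gy+zb\in Q$. Let $Q^+$ be the neighbourhood of $Q$ in $gV'$ of radius $1+|b|\max_{x\in K}|x|$. By \eqref{eq:linear}, $\diam(g^{-1}Q^+)\le\rho$ when $\Lambda$ is large. In particular, at most $C|g\eta'^k|R^{-k}$ of the sets $X_Q$ are non-empty. Let $Q(y)$ be the cube containing $gy$. Removing neighbourhoods of the walls gives
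\begin{equation}\label{eq:cubes}
 \frac{F(gK)}{|g\eta'^k|}=\frac{\sum_QF(X_Q)}{|g\eta'^k|}+O(e^\ell/R)=\int_{V'}R^{-k}F(X_{Q(y)})\dd y+O(e^\ell/R).
\end{equation}

Call $y\in V'$ exceptional if $y\in\CC$, or if $g\CC\cap Q(y)^+$ contains a ball of radius $\eps$. The exceptional points have measure at most $C(R,\ell,\eps)\gamma$. Suppose that $y$ is not exceptional, and put $Q=Q(y)$. By \eqref{eq:collar}, $X_Q$ lies in the $C\eps$-neighbourhood of $Q\times e^uK_{\eta',y}$. Conversely, let $z\in K_{\eta',y}$ and $p\in Q$. There is $y'\notin\CC$ with $|gy'+zb-p|\le\eps$. By \eqref{eq:collar}, there is $z'\in K_{\eta',y'}$ with $|z'-z|\le\eps e^{-\ell}$. This gives a point of $gK$ within $C\eps$ of $(p,e^uz)$, and it belongs to $X_Q$ unless $p$ is within $C\eps$ of the boundary of $Q$. So $Q\times e^uK_{\eta',y}$ also lies in the $C\eps$-neighbourhood of $X_Q$. By \eqref{eq:stable} and \eqref{eq:theta}, $R^{-k}F(X_Q)$ therefore lies between
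\[
 e^{\pm C\eps}\Theta(e^{u\pm C\eps}K_{\eta',y})\pm Ce^\ell/R.
\]
The integrands in \eqref{eq:between} and \eqref{eq:cubes} are at most $Ce^\ell$ and vanish outside a fixed ball. Choosing $R$ large and then $\gamma$ small proves the claim.

Dividing by $e^{(s-k)u}q(\eta')$ gives the lemma with $\varphi(g,\eta')q(\eta')$ in place of $h(g)$. The ratio of these two quantities tends to $1$ uniformly as $\Lambda\to\infty$. Indeed, every limit of $(L(g),\eta')$ consists of rank one operators with $|L_j\xi^j|=|\langle\eta'^j,\xi^j\rangle|$ for all $\xi$, because $\eta$ is adapted to $g$.
\end{proof}

For $r=e^{-t}$ with $t>\ell$, let
\[
 \WW=\{w:\alpha_{k+1}(A_w)\le e^\ell r<\alpha_{k+1}(A_{w^-})\}.
\]
The cylinders of these words partition $\Sigma$. Let $\WW'$ consist of those $w\in\WW$ for which $g=A_w/r$ satisfies \eqref{eq:shape}. Let $\WW_\eta$ consist of those $w\in\WW'$ for which $\eta$ is adapted to $A_w$. For $w\in\WW_\eta$ we have $\mu_\eta[w]\asymp\mu[w]$ and $|t+\sigma(A_w^\top,\eta)-\ell|\le C$. So \eqref{eq:window2} yields
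\begin{equation}\label{eq:average}
 \int\sum_{w\in\WW_\eta}\mu[w]f(A_w^\top\eta)\dd\nu(\eta)\le C\int f\dd\nu\qquad\text{for all }f\ge0.
\end{equation}

\begin{lemma}\label{lem:overlap}
For every $\rho$ and all sufficiently large $\Lambda$,
\[
 r^s\Bigl(\sum_{w\in\WW'}F(K_w/r)-F(K/r)\Bigr)\le C\int_{\FF\times[\ell-C,\infty)}(P\psi_0-\psi_0)+Ce^\ell\int D_\rho\dd\nu.
\]
\end{lemma}

\begin{proof}
For $w\in\WW'$, let $O_w$ be the part of $[K_w]_{4r}$ covered by the sets $[K_{w'}]_{4r}$ with $w'\in\WW'\setminus\{w\}$. Removing from each $K_w$ the points within $3r$ of another such $K_{w'}$ leaves sets at mutual distance at least $3r$. The $r$-neighbourhood of the removed part lies in $O_w$. So the left-hand side is at most $Cr^{s-d}\sum_w\LL^d(O_w)$.

Fix $\eta=(V,W)$, and let $S_w=\pr_W[K_w]_{4r}$ for $w\in\WW_\eta$. By \eqref{eq:linear} with $j=k+1$, the fibres of $\pr_W$ in $[K_w]_{4r}$ have diameter at most $Cr$. By \eqref{eq:adapted}, any two words of $\WW'$ both belong to $\WW_\eta$ for a set of $\eta$ of measure at least $c_0$. Consequently,
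\begin{equation}\label{eq:project}
 r^{s-d}\sum_{w\in\WW'}\LL^d(O_w)\le Cr^{s-k-1}\iint_W\Bigl(\sum_{w\in\WW_\eta}\one_{S_w}-1\Bigr)_+\dd\LL^{k+1}\dd\nu(\eta).
\end{equation}

Let $w\in\WW_\eta$ and $\eta'=A_w^\top\eta=(V',W')$. By \eqref{eq:linear} with $j=k$, every point of $S_w$ has the form $\pr_Wf_w(x+y)+pn_\eta$, where $x\in K$, $y\in V'$, $|y|\le C/\Lambda\le\rho$, and $|p|\le Cr$. If $\pr_{V'}x+y\notin\CC_\rho(\eta')$, then \eqref{eq:collar} shows that this point belongs to $K_w^{\eta,u}$ for all $u\le t-C_1$, where $C_1$ depends only on $\Phi$. The remaining points of $S_w$ have measure at most
\[
 Ce^\ell r\|\wedge^kA_w\|D_\rho(\eta')\le Ce^\ell r^{k+1-s}\mu[w]D_\rho(\eta').
\]
By \eqref{eq:average}, we may thus replace $S_w$ by $K_w^{\eta,u}$ in \eqref{eq:project} at a cost of $Ce^\ell\int D_\rho\dd\nu$.

Let $u\in[t-C_1-1,t-C_1]$. Add to $\WW_\eta$ all the missing siblings of its words and of their prefixes, so that the cylinders partition $\Sigma$. This can only increase the inner integral. By telescoping, the integral is at most
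\[
 \sum_z\Bigl(\sum_i\LL^{k+1}(K_{zi}^{\eta,u})-\LL^{k+1}(K_z^{\eta,u})\Bigr),
\]
where $z$ runs over the proper prefixes of the words in $\WW_\eta$. These prefixes satisfy $u+\sigma(A_z^\top,\eta)\ge\ell-C$. By \eqref{eq:cov}, the sum is at most $Cr^{k+1-s}Gf(\eta,u)$, where $f$ is the restriction of $P\psi_0-\psi_0$ to $\FF\times[\ell-C,\infty)$. Averaging over $\eta$ and $u$ and using \eqref{eq:green} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}(1)]
If $\alpha_{k+1}(g)\in[\lambda_0,1]$, then covering an ellipsoid gives $F(gK)\le Ch(g)$. By subadditivity and $\sum_ih(gA_i)=h(g)$, the same bound holds whenever $\alpha_{k+1}(g)\ge\lambda_0$. Hence
\begin{equation}\label{eq:trivial}
 r^sF(K_w/r)\le C\mu[w]\qquad\text{for all }w\in\WW.
\end{equation}

Given $\eps$, use Lemma \ref{lem:slices} to choose $\ell$ so large that the first term in Lemma \ref{lem:overlap} is at most $\eps$, and the supremum in Lemma \ref{lem:single} is at most $\eps$ outside a set of flags of $\nu$-measure $\eps$. Next choose $\rho$ so that the second term in Lemma \ref{lem:overlap} is at most $\eps$ and $\nu\{D_\rho>\gamma\}\le\eps$. Finally, fix $\Lambda$ large enough for both lemmas.

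By Lemma \ref{lem:gap}, the words in $\WW\setminus\WW'$ have total $\mu$-mass at most $\eps$ when $r$ is small. By \eqref{eq:adapted} and \eqref{eq:average}, for all $w\in\WW'$ outside a family of mass $C\eps$ there is an adapted $\eta$ such that $A_w^\top\eta$ avoids both exceptional sets of flags. For these $w$, Lemma \ref{lem:single} gives
\[
 |r^sF(K_w/r)-c_F\mu[w]|\le C\eps\mu[w].
\]
We use \eqref{eq:trivial} for the other words and sum. Subadditivity gives $r^sF(K/r)\le c_F+C\eps$, and Lemma \ref{lem:overlap} gives $r^sF(K/r)\ge c_F-C\eps$.
\end{proof}

\subsection{Typical translations}\label{sec:typical}
Let $\Pi_v$ and $K(v)$ be the coding map and the attractor for the translations $v\in\R^{d\kappa}$. We recall the transversality estimate of \cite{Fal,Sol}, in the form given in \cite{JPS}. If $\lambda<1/2$ and $B\subset\R^{d\kappa}$ is a ball, then
\[
 \LL^{d\kappa}\{v\in B:|\Pi_v\omega-\Pi_v\omega'|\le r\}\le C_B\prod_{i=1}^d\min\Bigl\{1,\frac r{\alpha_i(A_w)}\Bigr\}
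\]
for all $r>0$ and $\omega\ne\omega'$, where $w$ is the longest common prefix of $\omega$ and $\omega'$.

\begin{proof}[Proof of Theorem \ref{thm:general}(2)]
The measure $\mu$ has no atoms and does not depend on $v$. By the Cauchy--Schwarz inequality, $N_r(K(v))^{-1}\le(\mu\times\mu)\{|\Pi_v\omega-\Pi_v\omega'|\le2r\}$. Keeping either $k$ or $k+1$ factors in the product above, we get
\[
 \int_B\frac{\mathrm{d}v}{r^sN_r(K(v))}\le C\sum_w\varphi^s(A_w)\min\Bigl\{\Bigl(\frac{\alpha_{k+1}(A_w)}r\Bigr)^{s-k},\Bigl(\frac r{\alpha_{k+1}(A_w)}\Bigr)^{k+1-s}\Bigr\}.
\]
By \eqref{eq:window1}, this is bounded uniformly in $r$. Part (1) and Fatou's lemma show that $\lim_{r\downarrow0}r^sN_r(K(v))>0$ for almost every $v$. The other limit is comparable to this one.
\end{proof}

\section{Planar self-affine sets with the strong open set condition}\label{sec:plane}

From now on, $d=2$ and $\Phi$ satisfies the SOSC with the open set $U$. It remains to prove that $c_F>0$. A flag is now determined by its one-dimensional member, so we identify it with the angle $\theta\in\R/\pi\Z$ of the vector $e_\theta=(\cos\theta,\sin\theta)$. Put
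\[
 \Pi_\theta\omega=\langle e_\theta,\Pi\omega\rangle,\qquad r_w=r_w(\theta)=|A_w^\top e_\theta|,\qquad
 M(\theta,\omega,\rho)=\mu_\theta\{\omega':|\Pi_\theta\omega-\Pi_\theta\omega'|\le\rho\}.
\]
The definition of $\mu_\theta$ gives
\begin{equation}\label{eq:weights}
 \mu_\theta[w]\le Cr_w^s\quad\text{if }s<1,\qquad\mu_\theta[w]\le Cr_w\lambda^{(s-1)|w|}\quad\text{if }s>1,
\end{equation}
and
\begin{equation}\label{eq:zoom}
 \mu_\theta\{\omega'\in[\omega|_n]:|\Pi_\theta\omega-\Pi_\theta\omega'|\le\rho\}=\mu_\theta[\omega|_n]\,M(T^n(\theta,\omega),\rho/r_{\omega|_n}).
\end{equation}

\subsection{Correlation between projected cylinders}
Call $\beta\in[0,1)$ \emph{admissible} if there is $c>0$ such that $\PP\{M(\cdot,\rho)>\rho^\beta\}\le\rho^c$ for all small $\rho$. Trivially, $0$ is admissible. The main estimate of this section gains a fixed power over any admissible exponent.

\begin{lemma}\label{lem:key}
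Let $\beta$ be admissible, let $\zeta\in C_c^\infty(\R)$, and consider the following two cases:
\begin{enumerate}
\item $\beta\le\beta_0<1$ and $\mathcal D=\{(\omega,\omega'):\omega_1\ne\omega_1'\}$;
\item $s>1$, $\int\zeta=0$, and $\mathcal D=\Sigma\times\Sigma$.
\end{enumerate}
In either case there are $c,\gamma>0$ and measures $\mu_\theta^\delta$ on $\Sigma$ such that, for all small $\delta$, we have $\int\|\mu_\theta-\mu_\theta^\delta\|\dd\nu(\theta)\le\delta^c$ and
\begin{equation}\label{eq:key}
 \biggl|\iint_{\mathcal D}\zeta\Bigl(\frac{\Pi_\theta\omega-\Pi_\theta\omega'}\delta\Bigr)\dd(\mu_\theta^\delta\times\mu_\theta^\delta)(\omega,\omega')\dd\nu(\theta)\biggr|\le\delta^{\beta+\gamma}.
\end{equation}
The number $\gamma$ depends only on $\Phi$ and, in case (1), on $\beta_0$.
\end{lemma}

The gain comes from two properties of $\nu$, which we regard as a $\pi$-periodic measure on $\R$ when convenient. The first is an analogue of an estimate of Feng and Lau \cite{FLau} for self-similar measures.

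\begin{lemma}\label{lem:perfect}
There is $b\in(0,1)$ such that $\nu(B(\theta,b\rho))\le\frac1{200}\nu(B(\theta,\rho))$ for all $\theta$ and $0<\rho\le1$.
\end{lemma}

\begin{proof}
Put $\nu_g(E)=\int_{g^{-1}E}\varphi(g,\cdot)\dd\nu$. Then $\nu_g=\sum_i\nu_{gA_i^\top}$, and the mass of $\nu_g$ is comparable to $\varphi^s(g)$. The support of $\nu$ is infinite by (Z1). So there is $\eps_0\in(0,1)$ such that the complement of any three arcs of length at most $\eps_0$ has measure at least $\eps_0$.

Let $I=B(\theta,2\rho)$ and $I'=B(\theta,N\rho)$, with $N$ a large constant and $\rho$ small. Starting from the identity, repeatedly replace $g$ by the matrices $gA_i^\top$, and stop when the arc $g^{-1}I$ first has length at least $\eps_1$. Here $\eps_1$ is so small that the length is then at most $\eps_0$. Invariance of the cross-ratio of the endpoints of $I$ and $I'$ gives
\[
 \sin|g^{-1}I|\cdot\sin|\FF\setminus g^{-1}I'|\le C/N.
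\]
The two arcs are disjoint. For stopped $g$ and large $N$, it follows that $|\FF\setminus g^{-1}I'|\le\eps_0$. Also $\varphi(g,\cdot)\ge c\varphi^s(g)$ outside an arc of length $\eps_0$. Hence
\[
 \nu_g(I'\setminus I)\ge c\varphi^s(g)\ge c\nu_g(B(\theta,\rho)).
\]

Now consider the matrices not stopped after $n$ steps. By Lemma \ref{lem:gap} for the transposed system, all of them outside a family of total mass $o(1)$ satisfy $\alpha_2(g)/\alpha_1(g)=o(1)$ as $n\to\infty$. Such a $g$ maps the complement of an arc of length $o(1)$ into an arc of length $o(1)$, and $\varphi(g,\cdot)=o(\varphi^s(g))$ on the first arc. The second arc is not contained in $I$, so it misses $B(\theta,\rho)$. These matrices therefore contribute $o(1)$ to $\nu(B(\theta,\rho))$.

Summing over the stopped matrices gives $\nu(B(\theta,N\rho))\ge(1+c)\nu(B(\theta,\rho))$ for all small $\rho$, uniformly in $\theta$. The lemma follows by iteration.
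\end{proof}

Write $\widehat m(\xi)=\int e^{i\xi x}\dd m(x)$. For a measure $m$ on $\R$ of bounded mass, Plancherel's theorem and a dyadic decomposition give
\begin{equation}\label{eq:energy}
 \frac1R\int\Bigl(1+\frac{|\xi|}R\Bigr)^{-2}|\widehat m(\xi)|^2\dd\xi\le C\sup_xm(B(x,1/R)).
\end{equation}
Let $J$ be an interval of length at most $\Delta\le1$, and let $\theta_J\in J$. Put $z_J=\int_\R e^{-|\theta-\theta_J|/\Delta}\dd\nu(\theta)$, and let $\nu_J$ be the image of $z_J^{-1}\nu|_J$ under $\theta\mapsto(\theta-\theta_J)/\Delta$. The second property is a flattening estimate of the kind proved by Rossi and Shmerkin \cite{RS} and by Khalil \cite{Kha}. We need it uniformly in $J$, and we give a short direct proof.

\begin{lemma}\label{lem:flat}
For every $\eps>0$ there are $\tau,C>0$, independent of $\Delta$, $J$, and $\theta_J$, such that for all $R\ge1$ the set $\{\xi\in[-R,R]:|\widehat{\nu_J}(\xi)|>R^{-\tau}\}$ is covered by $CR^\eps$ unit intervals.
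\end{lemma}

\begin{proof}
Let $X_1,\ldots,X_m$ be independent copies of $(\theta-\theta_J)/\Delta$, where $\theta$ has the law $z_J^{-1}e^{-|\theta-\theta_J|/\Delta}\nu$. Then $\nu_J$ is at most $e$ times the law of $X_1$. Put $X=\sum_iX_i$ and $\rho=b/(3\sqrt m)$. For $n\ge1$, let $Y_{i,n}=X_i+\rho^nZ_{i,n}$, where the $Z_{i,n}$ are further independent variables with density $\frac12e^{-|z|}$.

Condition on all $Y_{i,l}$ with $l\le n$, where $n\ge0$. The $X_i$ remain independent. With respect to the rescaled $\nu$, each has a density whose logarithm is $2\rho^{-n}$-Lipschitz. By Lemma \ref{lem:perfect}, each $X_i$ lies in any given interval of radius $b\rho^n$ with conditional probability at most $e^4/200<1/2$. The Kolmogorov--Rogozin inequality \cite{Rog} says that the sum of $m$ independent variables with this property lies in any such interval with probability at most $C_0/\sqrt m$, where $C_0$ is absolute.

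Fix $x\in\R$ and let $E_n$ be the event $|\sum_iY_{i,n}-x|\le3\sqrt m\rho^n=b\rho^{n-1}$. By the preceding paragraph, $E_1\cap\cdots\cap E_n$ has probability at most $(C_0/\sqrt m)^n$. On the other hand, this event occurs if $|X-x|\le\rho^n$ and $|\sum_iZ_{i,l}|\le2\sqrt m$ for all $l\le n$. The latter condition is independent of $X$, and by Chebyshev's inequality it has probability at least $2^{-n}$. So $|X-x|\le\rho^n$ has probability at most $(2C_0/\sqrt m)^n$. Fix $m$ so large that $2C_0/\sqrt m\le\rho^{1-\eps/2}$.

Applying \eqref{eq:energy} to the $m$-fold convolution of $\nu_J$ now gives $\int_{-2R}^{2R}|\widehat{\nu_J}|^{2m}\le CR^{\eps/2}$. Since $\widehat{\nu_J}$ is $e$-Lipschitz, the unit neighbourhood of each point of the set in question contributes at least $cR^{-(2m+1)\tau}$ to this integral. Take $\tau=\eps/(4m+2)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
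In case (1), let $\eps_1=(1-\beta_0)/6$. In case (2), let $\eps_1=(s-1)\log\lambda/(24\log\lambda_0)$. In both cases $\eps_1\le1/6$. Take $\tau$ from Lemma \ref{lem:flat} for $\eps_1$, and put
\[
 \gamma=\tfrac12\min\{\tau,\eps_1\},\qquad\eps=\gamma/4,\qquad\Delta=\delta^{2/3},\qquad R=\delta^{-1/3}.
\]

We first define the measures. Call $(\theta,\omega)$ \emph{regular} if, for all $0\le n\le\lceil\log\delta/\log\lambda\rceil$,
\begin{enumerate}
\item[(R1)] $M(T^n(\theta,\omega),\rho)\le\delta^{-\eps}\rho^\beta$ for all $\rho>0$,
\item[(R2)] $\|A_{\omega|_n}\|\le\delta^{-\eps}r_{\omega|_n}(\theta)$,
\item[(R3)] $\dist(\Pi(\omega_{n+1}\omega_{n+2}\cdots),\R^2\setminus U)\ge\delta^\eps$.
\end{enumerate}
For each $n$, each condition fails with $\PP$-probability at most $C\delta^c$. For (R1), only $\rho<\delta^\eps$ matters, and we use invariance and admissibility at dyadic radii. A word $w$ violating (R2) has $\mu_\theta[w]\le C\delta^{\eps s_*}\mu[w]$. For (R3), fix a word $w_0$ with $K_{w_0}\subset U$. If $w_0$ occurs among the next $l$ letters, then the distance is at least $c\lambda_0^l$, and the probability that it does not occur decays exponentially in $l$. So irregular pairs have measure at most $\delta^c$ for small $\delta$.

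Partition $[0,\pi)$ into intervals $J$ with lengths in $[\Delta/2,\Delta]$. Choose $\theta_J\in J$ at which the $\mu_\theta$-measure of the irregular $\omega$ does not exceed its $\nu$-average over $J$; if $\nu(J)=0$, choose any point. For $\theta\in J$, let $\mu_\theta^\delta$ be the restriction of $\mu_{\theta_J}$ to those $\omega$ for which $(\theta_J,\omega)$ is regular. The total variation bound follows from \eqref{eq:holder}. Since $\sum_Jz_J\le C$, it suffices to show that each $J$ contributes at most $Cz_J\delta^{\beta+2\gamma-3\eps}$ to \eqref{eq:key}.

Fix $J$, and write $e_J=e_{\theta_J}$ and $e_J^\perp=e_{\theta_J+\pi/2}$. Let $a$ and $a'$ range over the words with $r_a(\theta_J)\le\Delta<r_{a^-}(\theta_J)$ whose cylinders contain a regular sequence. Choose such a sequence for each $a$, let $x_a\in K_a$ be its image, and put
\[
 p_a=\mu_{\theta_J}[a],\qquad D_{aa'}=\langle e_J^\perp,x_a-x_{a'}\rangle.
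\]
By (R2), $\diam K_a\le C\delta^{-\eps}\Delta$. So, for $x\in K_a$, $x'\in K_{a'}$, and $\theta\in J$,
\begin{equation}\label{eq:taylor}
 \langle e_\theta,x-x'\rangle=\langle e_J,x-x'\rangle+(\theta-\theta_J)D_{aa'}+O(\delta^{4/3-\eps}).
\end{equation}
The projection of $K_a$ in the direction $e_J$ has diameter at most $C\Delta$. Hence only pairs with $|\langle e_J,x_a-x_{a'}\rangle|\le C\Delta$ contribute, and we write $a\sim a'$ for these. Let $m_a$ be the image of $p_a^{-1}\mu_{\theta_J}^\delta|_{[a]}$ under $\Pi_{\theta_J}/\Delta$. By (R1) with $n=0$ and $n=|a|$, and by \eqref{eq:zoom},
\begin{equation}\label{eq:twoscales}
 \sum_{a'\sim a}p_{a'}\le C\delta^{-\eps}\Delta^\beta,\qquad\sup_xm_a(B(x,1/R))\le C\delta^{-\eps}R^{-\beta}.
\end{equation}
The product of these two bounds is $C\delta^{\beta-2\eps}$.

By \eqref{eq:twoscales}, dropping the error term in \eqref{eq:taylor} costs at most $Cz_J\delta^{\beta+1/3-3\eps}$. Write $\zeta(x)=\int\check\zeta(\xi)e^{i\xi x}\dd\xi$. What remains is $z_J$ times
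\begin{equation}\label{eq:fourier}
 \sum_{a\sim a'}\frac{p_ap_{a'}}R\int\check\zeta(\xi/R)\,\widehat{m_a}(\xi)\overline{\widehat{m_{a'}}(\xi)}\,\widehat{\nu_J}(D_{aa'}\xi)\dd\xi,
\end{equation}
where in case (1) the words $a$ and $a'$ have different first letters. The range $|\xi|>R^2$ contributes $O(\delta^2)$, since $\check\zeta$ decays rapidly. By Lemma \ref{lem:flat}, the symmetric set
\[
 S=\{\xi:|\xi|\le1/\delta,\ |\widehat{\nu_J}(\xi)|>\delta^\tau\}
\]
is covered by $C\delta^{-\eps_1}$ unit intervals. By \eqref{eq:energy} and \eqref{eq:twoscales}, the part of \eqref{eq:fourier} with $|\xi|\le R^2$ and $D_{aa'}\xi\notin S$ is at most $C\delta^{\beta+\tau-2\eps}$. It remains to treat the part with $D_{aa'}\xi\in S$. For this we note that $K\subset\overline U$, so the SOSC and (R3) give
\begin{equation}\label{eq:separated}
 |x_a-x_{a'}|\ge\lambda_0^n\delta^\eps\qquad\text{if }n\le\min\{|a|,|a'|\}\text{ and }a|_n\ne a'|_n.
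\end{equation}

In case (1), it follows that $|D_{aa'}|\ge c\delta^\eps$. The relevant $\xi$ thus form a set of measure at most $C\delta^{-\eps_1-\eps}$, and their contribution is at most
\[
 C\delta^{-\eps}\Delta^\beta R^{-1}\delta^{-\eps_1-\eps}=C\delta^{\beta+(1-\beta)/3-\eps_1-2\eps}\le C\delta^{\beta+\eps_1-2\eps}.
\]

In case (2), $\check\zeta(0)=0$, so the range $|\xi|\le R^{1/2}$ contributes at most $C\delta^{\beta+1/6-2\eps}$. Fix $a$ and $|\xi|>R^{1/2}$, and consider those $a'\sim a$ for which $D_{aa'}\xi$ lies in a given unit interval. Their points $x_{a'}$ are within $C\delta^{1/6}$ of each other. By \eqref{eq:separated}, these words share a prefix $w$ of length $n=\lfloor\log\delta/(12\log\lambda_0)\rfloor$. By \eqref{eq:zoom}, (R1), and \eqref{eq:weights}, their total weight is at most
\[
 Cr_w\lambda^{(s-1)n}\delta^{-\eps}(\Delta/r_w)^\beta\le C\delta^{2\eps_1-\eps}\Delta^\beta.
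\]
So the words $a'\sim a$ with $D_{aa'}\xi\in S$ have total weight at most $C\delta^{\eps_1-\eps}\Delta^\beta$. Now use $2|\widehat{m_a}\widehat{m_{a'}}|\le|\widehat{m_a}|^2+|\widehat{m_{a'}}|^2$, the symmetry between $a$ and $a'$, and \eqref{eq:energy}. The contribution is again at most $C\delta^{\beta+\eps_1-2\eps}$.
\end{proof}

\subsection{Positivity of the limit}
Iterating the first case of Lemma \ref{lem:key} brings the admissible exponent up to its natural limit $\bar s=\min\{s,1\}$.

\begin{lemma}\label{lem:boot}
Every $\beta\in[0,\bar s)$ is admissible. If $s<1$, then there is $C$ such that $\PP\{M(\cdot,\rho)\le C\rho^s\}\ge1/2$ for all small $\rho$.
\end{lemma}

\begin{proof}
Let $\beta\le\beta_0<1$ be admissible, and apply Lemma \ref{lem:key}(1) with $\zeta\ge\one_{[-1,1]}$. Split $\mu_\theta=\mu_\theta'+\mu_\theta''$, where $\mu_\theta'$ is the minimum of $\mu_\theta$ and $\mu_\theta^\delta$. By Markov's inequality,
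\[
 \mu_\theta'\{\omega':\omega_1'\ne\omega_1,\ |\Pi_\theta\omega-\Pi_\theta\omega'|\le\delta\}\le\delta^{\beta+\gamma/2}
\]
outside a set of $(\theta,\omega)$ of measure $C(\delta^c+\delta^{\gamma/2})$. By the weak type maximal inequality for the measure $\Pi_\theta\mu_\theta$ on $\R$,
\[
 \mu_\theta''\{\omega':|\Pi_\theta\omega-\Pi_\theta\omega'|\le\rho\}\le\delta^{c/2}M(\theta,\omega,\rho)\qquad\text{for all }\rho>0
\]
outside a set of measure $C\delta^{c/2}$. Put $\beta'=\beta+\gamma/3$ and decrease $c$. In view of \eqref{eq:zoom}, we obtain for each small dyadic $\delta$ a set $B_\delta$ with $\PP(B_\delta)\le\delta^c$, outside which
\begin{equation}\label{eq:recursion}
 (1-\rho^c)M(\theta,\omega,\rho)\le\mu_\theta[\omega_1]M(T(\theta,\omega),\rho/r_{\omega_1})+\rho^{\beta'}\qquad\text{for all }\rho\in(\delta/2,\delta].
\end{equation}

Let $\rho<\rho_*$ with $\rho_*$ small. The radii $\rho_n=\rho/r_{\omega|_n}$ increase at least geometrically. Let $N$ be the first index with $\rho_N>\rho_*$. Apply \eqref{eq:window2} to $S_n=\log r_{\omega|_n}$ and $f=\one_{B_\delta}$, and sum over the dyadic $\delta\le2\rho_*$. This shows that, outside a set of measure $C\rho_*^c$, inequality \eqref{eq:recursion} holds at $T^n(\theta,\omega)$ with radius $\rho_n$ for every $n<N$. The product of the factors $1-\rho_n^c$ is bounded below. Iterating and using \eqref{eq:weights}, we get
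\begin{equation}\label{eq:iterate}
 M(\theta,\omega,\rho)\le C\rho^{\bar s}\Bigl(\rho_*^{-\bar s}+\sum_{n<N}\rho_n^{\beta'-\bar s}\Bigr).
\end{equation}

Taking $\rho_*$ to be a small power of $\rho$ shows that every exponent less than $\min\{\beta',\bar s\}$ is admissible. Since $\gamma$ does not depend on $\beta\le\beta_0$, any $\beta_0<\bar s$ is reached from $0$ in finitely many steps.

If $s<1$, take $\beta_0=s$ and an admissible $\beta<s$ for which $\beta'>s$. Then the sum in \eqref{eq:iterate} is bounded. The second claim follows by taking $\rho_*$ to be a small constant.
\end{proof}

\begin{lemma}\label{lem:ac}
If $s>1$, then $\Pi_\theta\mu_\theta$ is absolutely continuous for $\nu$-almost every $\theta$.
\end{lemma}

\begin{proof}
Take a real $f\in C_c^\infty(\R)$ with integral one. Put $g(x)=2f(2x)-f(x)$ and $g_\delta(x)=\delta^{-1}g(x/\delta)$. Apply Lemma \ref{lem:key}(2) with $\zeta(x)=\int g(x+y)g(y)\dd y$ and an admissible $\beta>1-\gamma/2$, which exists by Lemma \ref{lem:boot}. Then \eqref{eq:key} gives
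\[
 \int\|(\Pi_\theta\mu_\theta^\delta)*g_\delta\|_2^2\dd\nu(\theta)\le\delta^{\gamma/2}.
\]
The supports are uniformly bounded, so $\int\|(\Pi_\theta\mu_\theta)*g_\delta\|_1\dd\nu(\theta)\le C(\delta^{\gamma/4}+\delta^c)$. This is summable over $\delta=2^{-n}$. Hence, for $\nu$-almost every $\theta$, the convolutions of $\Pi_\theta\mu_\theta$ with $2^nf(2^n\cdot)$ converge in $L^1(\R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
By Theorem \ref{thm:general}(1), both limits exist and are finite. They are comparable, so it suffices to show that one of them is positive.

Suppose that $s<1$. By Lemma \ref{lem:boot}, for each small $\rho$ there is $\theta$ such that $M(\theta,\omega,\rho)\le C\rho^s$ on a set of $\mu_\theta$-measure at least $1/2$. The preimage under $\Pi$ of a ball of radius $\rho/2$ meets this set in measure at most $C\rho^s$. Hence $N_{\rho/2}(K)\ge c\rho^{-s}$.

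Suppose that $s>1$. By Lemma \ref{lem:ac}, $\LL^1(\pr_VK)>0$ for $\nu$-almost every flag $\eta=(V,\R^2)$. Fix a word $w_0$ and a number $\ell$ with $[K_{w_0}]_{e^{-\ell}}\subset U$, and define
\[
 f(\eta,u)=\one_{[\ell,\ell-\log\lambda)}(u)\,\frac{\Psi_0(\eta,u;K_{w_0})}{q(\eta)}.
\]
By \eqref{eq:eigen}, the image of $\nu$ under $A_{w_0}^\top$ is absolutely continuous with respect to $\nu$. So almost every projection of $K_{w_0}$ also has positive length, and $\int f>0$.

For fixed $(\eta,t)$, no word that contributes to $Gf(\eta,t)$ is a prefix of another, because each letter decreases $u$ by at least $-\log\lambda$. For each such word $w$, the set $K_{ww_0}^{\eta,t}$ is contained in $K^{\eta,t}\cap f_w(U)$. These sets are therefore disjoint, and \eqref{eq:cov} gives $\psi_0\ge Gf$. By Theorem \ref{thm:renewal}, the limit of $\psi_0$ is at least $\chi^{-1}\int f>0$. Lemma \ref{lem:slices} now gives $c_F>0$.
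\end{proof}

\end{document}
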